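\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\reg}{\mathrm{reg}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[K\"ahler-Einstein metrics via the heat kernel]{Equivariant
K-stability and K\"ahler-Einstein metrics via the heat kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Datar and Sz\'ekelyhidi that a
Fano manifold is K\"ahler-Einstein if it is K-stable for the special
degenerations commuting with a compact group of automorphisms. The
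argument does not use Gromov-Hausdorff limits, geodesics in the space of
K\"ahler potentials, or the minimal model program. Its main new
ingredient is a direct proof of the partial $C^0$-estimate by means of
the heat kernel.
\end{abstract}

\maketitle

\section{Introduction}
Consider an $n$-dimensional Fano manifold $M$. By the work of
Chen-Donaldson-Sun~\cite{CDS} (see also Tian~\cite{Tian15}), the
existence of a K\"ahler-Einstein metric on $M$ is decided by
K-stability. To apply this to examples one wants to use the symmetries of
$M$ to reduce the number of degenerations that have to be tested, and
Datar-Sz\'ekelyhidi~\cite{DSz} showed that this is legitimate. Our
purpose is to prove their theorem using only classical tools.

\begin{thm}\label{thm:main}
Let $G$ be a compact group of holomorphic automorphisms of $M$. If
$(M,K_M^{-1})$ is K-stable for $G$-equivariant special degenerations,
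then there is a K\"ahler-Einstein metric on $M$.
\end{thm}

As in \cite{DSz}, K-stability is meant in the sense often called
K-polystability; see Definition~\ref{defn:K}. Nothing is assumed about
$\mathrm{Aut}(M)$, and $G$ may be disconnected or trivial. We do not treat
the extension to K\"ahler-Ricci solitons that is also given in \cite{DSz}.

We know of three approaches to Theorem~\ref{thm:main}, and each rests on a
large body of theory. The original proof follows Aubin's continuity path.
It needs the partial $C^0$-estimate of \cite{Sz}, and through this the
theory of Cheeger-Colding~\cite{CC} and the analysis of tangent cones in
\cite{DS, CDS}. It also needs a singular, twisted form of Berndtsson's
uniqueness theorem~\cite{Ber}. The proof of Chen-Sun-Wang~\cite{CSW} uses
the compactness theory of Chen-Wang~\cite{CW} for the K\"ahler-Ricci flow.
Finally, the variational method~\cite{BBJ, Li22} (see also the short
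argument of Zhang~\cite{Zhang} in the uniformly stable case) can be
combined with theorems of Liu-Xu-Zhuang~\cite{LXZ} and
Zhuang~\cite{Zhuang}, which depend on the minimal model program.

We use none of these results, but we keep the plan of \cite{CDS, DSz}. We
embed $M$ in projective space using the metrics along the continuity path,
take a limit, show that its stabilizer is reductive, and deduce that the
limit is reached by a one-parameter subgroup. There are three
simplifications. The first and largest is a direct proof of the following
form of Tian's partial $C^0$-estimate~\cite{Tian90}.

\begin{thm}\label{thm:C0}
Given $n$ and $\kappa>0$ there are $l_0, c>0$ with the following
property. Let $(M,\omega)$ be a compact K\"ahler manifold of dimension
$n$, and $L$ a Hermitian holomorphic line bundle with curvature
$-\sqrt{-1}\omega$. Suppose that $\Ric(\omega)\geq 0$ and that all unit
balls have volume at least $\kappa$. Then for each $x\in M$ there are an
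integer $1\leq l\leq l_0$ and a nonzero $s\in H^0(M,L^l)$ such that
$|s(x)|\geq c\sup_M|s|$.
\end{thm}

The statement is known: see Donaldson-Sun~\cite{DS} for two-sided Ricci
bounds, \cite{Sz, CW} for the Fano case, and Liu-Sz\'ekelyhidi~\cite{LSz}
for arbitrary lower bounds. As in \cite{DS}, we project an approximately
holomorphic Gaussian section onto the holomorphic ones. The difference is
that we build the Gaussian on $M$ itself, and not on a tangent cone. Its
modulus is a power of the heat kernel, at a scale chosen with the entropy
formula of Perelman and Ni~\cite{Ni} (this way of finding good scales is
familiar from, for instance, \cite{CJN}). Its phase comes from volume
comparison on the unit circle bundle of $L$, and is then improved using a
Bochner formula.

The second simplification concerns the twisting form in the continuity
method. In \cite{DSz}, and later in \cite{RSz}, its limit is treated as a
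current and approximated by many divisors. We observe that for a
Fubini-Study form the limit is determined by a single matrix, so that the
problem is finite dimensional from the start. Third, we prove reductivity
by Matsushima's eigenfunction argument~\cite{Mat}, in a form related to
\cite[Lemma 6.9]{Tian15}. The required bound on Hamiltonians comes from
the arithmetic-geometric mean inequality.

Our main external inputs are the results of Yau and Aubin which start the
continuity method, standard comparison and heat kernel estimates, Ni's
formula, the $L^2$-theorems of H\"ormander and Skoda, Evans-Krylov theory,
and the Hilbert-Mumford criterion.

Section~\ref{sec:setup} contains the definitions and the statements of
three propositions, from which Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:main}. Theorem~\ref{thm:C0} is proved in
Section~\ref{sec:C0}, which can be read on its own. The three propositions
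are proved in Sections~\ref{sec:limit} and~\ref{sec:red}.

\section{Special degenerations and the continuity path}\label{sec:setup}
We write $\Delta=2\,\mathrm{tr}_\omega\ddbar$ for the Riemannian
Laplacian. Outside Section~\ref{sec:C0} we let $L=K_M^{-1}$ and
$V=(2\pi c_1(M))^n$.

If $L^m$ is very ample, its sections embed $M$ in $\mathbf{P}^N$, and $G$
acts linearly on $\mathbf{C}^{N+1}$. The centralizer $\Gamma$ of $G$ in
$GL(N+1,\mathbf{C})$ is a product of general linear groups. Given a
Hermitian norm on $\mathbf{C}^{N+1}$ and a matrix $\xi$, we set
\[ \omega_{FS}=\frac1m\ddbar\log|Z|^2,\qquad
   h_\xi=\frac1m\frac{\langle\xi Z,Z\rangle}{|Z|^2}. \]

Let $W\subset\mathbf{P}^N$ be a normal variety, with affine cone
$\widehat W$, and suppose that $K_W^m\otimes\mathcal{O}(1)$ has a nowhere
vanishing holomorphic section $\Omega$ over $W_\reg$. We think of
$\Omega(Z)$ as an $m$-canonical form at $[Z]$ which depends linearly on
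$Z$ in the line $[Z]$. Then
\[ d\nu=|\Omega(Z)|^{2/m}|Z|^{-2/m} \]
is a volume form on $W_\reg$. It has finite mass exactly when $W$ is log
terminal~\cite[Lemma 3.2]{BBEGZ}, and in this case we say that
$W\subset\mathbf{P}^N$ is \emph{$\mathbf{Q}$-Fano}. By normality $\Omega$
is unique up to scale. Hence if the flow of a matrix $\xi$ preserves $W$,
then $(e^{z\xi})^*\Omega=e^{z\gamma(\xi)}\Omega$ for a number
$\gamma(\xi)$ depending linearly on $\xi$. The Futaki
invariant~\cite{DT}, normalized as in \cite{DSz}, is
\begin{equation}\label{eq:Fut}
\Fut(W,\xi)=\frac1V\int_W h_\xi\,\omega_{FS}^n
 -\frac{\int_W h_\xi\,d\nu}{\int_W d\nu}
 =\frac1V\int_W h_\xi\,\omega_{FS}^n-\frac{\gamma(\xi)}{m}.
\end{equation}
The second equality follows by differentiating the constant
$\int_W(e^{z\xi})^*d\nu$ at $z=0$.

Suppose that $g\in\Gamma$, that $\lambda(z)=z^\xi$ is a homomorphism
$\mathbf{C}^*\to\Gamma$, and that the limit
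$W=\lim_{z\to0}\lambda(z)gM$ in the Hilbert scheme is $\mathbf{Q}$-Fano.
The resulting family over $\mathbf{C}$ is a special degeneration in the
sense of Tian~\cite{Tian97}, with a fiberwise action of $G$ commuting with
$\mathbf{C}^*$. Its Futaki invariant is \eqref{eq:Fut}, computed with a
norm for which $\xi$ is Hermitian.

\begin{defn}\label{defn:K}
We call $M$ K-stable for $G$-equivariant special degenerations if
$\Fut(W,\xi)\geq0$ for all $m, g,\lambda$ as above, and equality implies
that $W$ is biholomorphic to $M$.
\end{defn}

\subsection*{The continuity path}
Fix $m_0$ such that $L^{m_0}$ is very ample and its sections generate
$\bigoplus_k H^0(M,L^{km_0})$. Let $\alpha$ be the restriction of
$\omega_{FS}$ to $M$, for $m=m_0$ and some $G$-invariant norm. Composing
with a Veronese map, we see that for every multiple $m$ of $m_0$ there is
a $G$-invariant norm for which $\alpha=\omega_{FS}|_M$. We use this norm
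unless we say otherwise. Consider the equations
\begin{equation}\label{eq:path}
\Ric(\omega_t)=t\omega_t+(1-t)\alpha
\end{equation}
for $G$-invariant K\"ahler metrics $\omega_t\in 2\pi c_1(M)$. There is a
solution for $t=0$ by Yau~\cite{Yau}, and the set of $t\in[0,1)$ with a
solution is open by Aubin~\cite{Aub}. Let $T\in(0,1]$ be the largest
number such that there are solutions for all $t\in[0,T)$. If $T<1$, then
by openness there is no solution for $t=T$. Choose $t_j\nearrow T$ with
$t_j\geq T/2$, and write $\omega_j$ for a solution at $t_j$. We pass to
subsequences without comment.

\begin{prop}\label{prop:limit}
There are a multiple $m$ of $m_0$ and $B_j\in\Gamma$ such that $M_j=B_jM$
converges in the Hilbert scheme to some $W$, the matrices
$A_j=B_j^{-1}/\|B_j^{-1}\|$ converge to some $A\neq 0$, and the following
hold.
\begin{enumerate}
\item $W$ is $\mathbf{Q}$-Fano and lies in no hyperplane.
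\item Let $W^\circ=W_\reg\setminus\{AZ=0\}$. Put $U=W^\circ$ if $T<1$, and
$U=W_\reg$ if $T=1$. There is a bounded, smooth, $G$-invariant function
$u$ on $U$ such that $\omega=\omega_{FS}+\ddbar u$ is a K\"ahler metric.
With $\phi=\frac1m\log|Z|^2+u$ and a suitable scaling of $\Omega$,
\begin{equation}\label{eq:MA}
\omega^n=|\Omega(Z)|^{2/m}\,e^{-T\phi}\,|AZ|^{-2(1-T)/m}.
\end{equation}
\item The metrics $\omega_j$, moved to $M_j$ by $B_j$, converge to $\omega$
smoothly on compact subsets of $W^\circ$. Moreover
$\omega_{FS}\leq C\omega$ and $|\nabla u|_\omega\leq C$.
\end{enumerate}
\end{prop}

The group $\Gamma$ acts on the product of the Hilbert scheme with the
projective space of matrices, by $g\cdot(Y,[A])=(gY,[Ag^{-1}])$. Define
\[ (x_0,y_0)=\begin{cases}
\big((M,[I]),\,(W,[A])\big) & \text{if }T<1,\\
(M,\,W) & \text{if }T=1.\end{cases} \]
In both cases $B_j\cdot x_0\to y_0$. Let $S\subset\Gamma$ be the
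stabilizer of $y_0$, and $\mathfrak{s}$ its Lie algebra. Note that $S$
preserves $U$. For $\xi\in\mathfrak{s}$ we define $a(\xi)$ by
$A\xi=a(\xi)A$ if $T<1$, and we put $a(\xi)=0$ if $T=1$.

\begin{prop}\label{prop:red}
The group $S$ is reductive.
\end{prop}

\begin{prop}\label{prop:Fut}
For $\xi\in\mathfrak{s}$, and for any choice of Hermitian norm in
\eqref{eq:Fut}, we have
\[ \Fut(W,\xi)=(1-T)\left(\frac1V\int_W h_\xi\,\omega_{FS}^n
   -\frac{a(\xi)}{m}\right). \]
\end{prop}

\section{Proof of the main theorem}\label{sec:main}
We need a standard substitute for Luna's slice theorem, taken from
Donaldson~\cite[Proposition 1]{Don}. We include its proof.

\begin{lem}\label{lem:Luna}
Let a reductive group $\Gamma$ act linearly on a projective space, and
suppose that $y_0\in\overline{\Gamma x_0}$ has reductive stabilizer $S$.
Then $y_0=\lim_{z\to0}\lambda(z)g\cdot x_0$ for some $g\in\Gamma$ and some
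homomorphism $\lambda:\mathbf{C}^*\to S$.
\end{lem}
\begin{proof}
As $S$ is reductive, $y_0$ is the origin of an affine chart on which $S$
acts linearly, and this chart splits $S$-invariantly as
$T_{y_0}(\Gamma y_0)\oplus E$. The action map on $\Gamma\times E$ is a
submersion at $(1,y_0)$, so $y_0$ lies in the closure of
$Y=\Gamma x_0\cap E$. Write
$\mathrm{Lie}(\Gamma)=\mathfrak{s}\oplus\mathfrak{m}$. For all $p$ in a
Zariski neighborhood of $y_0$ in $E$, the space $\mathfrak{m}\cdot p$ is a
complement to $E$, while $\mathfrak{s}\cdot p\subset E$. In this
neighborhood $Y$ is therefore smooth with $T_pY=\mathfrak{s}\cdot p$, so
each of its finitely many components lies in a single $S$-orbit. One of
these orbits has the origin in its closure, and the Hilbert-Mumford
criterion gives $\lambda$.
\end{proof}

We apply the lemma to the points $x_0,y_0$ of Section~\ref{sec:setup},
using the Pl\"ucker and Segre embeddings and Proposition~\ref{prop:red}.
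We obtain $g\in\Gamma$ and $\lambda(z)=z^\xi$ with $\xi\in\mathfrak{s}$.
In particular $W=\lim_{z\to 0}\lambda(z)gM$ is the central fiber of a
$G$-equivariant special degeneration.

\subsection{The case $T<1$}
Here we also know that $[A]=\lim_{z\to0}[g^{-1}z^{-\xi}]$. So $A$ is a
multiple of $g^{-1}\Pi$, where $\Pi$ is the spectral projection for the
largest eigenvalue $\mu_{\max}$ of $\xi$. Hence $a(\xi)=\mu_{\max}$.

Suppose that $\xi$ is a scalar matrix. Then $W=gM$ and $[A]=[g^{-1}]$, so
$U=W$. Taking the Ricci form of \eqref{eq:MA} shows that $g^*\omega$
solves \eqref{eq:path} for $t=T$, which is impossible.

So $\xi$ is not a scalar. Choose a norm for which $\xi$ is Hermitian. Then
$h_\xi\leq\mu_{\max}/m$, with equality only on a proper linear subspace.
This subspace does not contain $W$, so Proposition~\ref{prop:Fut} gives
$\Fut(W,\xi)<0$. This contradicts K-stability, and so the case $T<1$ does
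not occur.

\subsection{The case $T=1$}
Now Proposition~\ref{prop:Fut} gives $\Fut(W,\xi)=0$, and K-stability
implies that $W$ is biholomorphic to $M$. Then $U=W$, and \eqref{eq:MA}
says that the smooth metric $\omega$ satisfies $\Ric(\omega)=\omega$. This
proves Theorem~\ref{thm:main}. \qed

\section{The partial $C^0$-estimate}\label{sec:C0}
In this section $(M,\omega,L)$ is as in Theorem~\ref{thm:C0}, $g$ is the
Riemannian metric, and $c,C$ are positive constants depending only on
$n,\kappa$. By Bishop-Gromov, $\Vol\,B(x,r)\geq\kappa r^{2n}$ for
$r\leq1$. So the curvature and volume hypotheses persist when the metric
is scaled up.

We recall some standard estimates. The heat kernel
satisfies~\cite{CY, LY}
\begin{equation}\label{eq:heat}
(4\pi\tau)^{-n}e^{-d(x,y)^2/4\tau}\leq H_\tau(x,y)\leq C\tau^{-n}
\qquad(0<\tau\leq1).
\end{equation}
For Lipschitz functions $w$ we have (see \cite[Section 4.7]{BGL})
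\begin{equation}\label{eq:BL}
|\nabla e^{\tau\Delta}w|^2\leq e^{\tau\Delta}|\nabla w|^2,\qquad
e^{\tau\Delta}(w^2)-(e^{\tau\Delta}w)^2\leq
2\tau\,e^{\tau\Delta}|\nabla w|^2.
\end{equation}
Consider a Hermitian holomorphic line bundle with curvature
$-\sqrt{-1}b\omega$, where $b\geq1$. By H\"ormander's estimate, the
orthogonal projection $s$ of a smooth section $s_0$ onto the holomorphic
sections satisfies
\begin{equation}\label{eq:Hor}
\|s-s_0\|_{L^2}\leq\|\dbar s_0\|_{L^2}.
\end{equation}
Holomorphic sections satisfy
\begin{equation}\label{eq:sup}
\sup_M\big(|s|^2+b^{-1}|\nabla s|^2\big)\leq Cb^n\|s\|_{L^2}^2.
\end{equation}
Indeed, by Bochner's formula and $\Ric\geq0$, both $w=|s|^2$ and
$w=|\nabla s|^2$ satisfy $\Delta w\geq-Cbw$. Therefore
$w\leq e^Ce^{\Delta/b}w\leq Cb^n\|w\|_{L^1}$, and
$\|\nabla s\|^2_{L^2}=nb\|s\|^2_{L^2}$.

The proof of Theorem~\ref{thm:C0} uses three lemmas. The first takes the
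place of the holonomy argument in \cite{DS}.

\begin{lem}\label{lem:circle}
There are $q_0,c_0>0$, depending only on $n,\kappa$, such that for each
$x\in M$ some power $L^q$ with $1\leq q\leq q_0$ has a Lipschitz section
$\sigma$ satisfying $|\sigma|\leq1$, $|\nabla\sigma|\leq1$ and
$|\sigma(x)|\geq c_0$.
\end{lem}
\begin{proof}
Give the unit circle bundle $P\subset L$ the metric $g+\vartheta^2$, where
$\vartheta$ is the connection form, so that the fibers have length $2\pi$.
Since $d\vartheta=\pm\omega$ is parallel, the Ricci tensor of $P$ is
$\Ric_g-\frac12g+\frac n2\vartheta^2$, and in particular it is bounded
below by $-\frac12$. Fix $p\in P$ over $x$, and let
$\ell=\max_\theta d_P(p,e^{i\theta}p)\in(0,\pi]$. The ball $B_P(p,2\ell)$
contains all the fibers over $B(x,\ell/\pi)$. Bishop's inequality in
dimension $2n+1$ then gives
\[ 2\pi\kappa(\ell/\pi)^{2n}\leq\Vol\,B_P(p,2\ell)\leq C\ell^{2n+1}, \]
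and so $\ell\geq c$.

Let $w=\min\{1,d_P(p,\cdot)\}$, and define
\[ w_q(p')=\frac1{2\pi}\int_0^{2\pi}e^{iq\theta}w(e^{i\theta}p')\,d\theta
\qquad(p'\in P). \]
This equivariant function is a section of $L^q$, with $|w_q|\leq1$ and
$|\nabla w_q|\leq1$. On the fiber through $p$ the function $w$ is
$1$-Lipschitz and has oscillation at least $c$. By Parseval's identity
\[ \sum_{q\neq0}|w_q(p)|^2\geq c',\qquad \sum_q q^2|w_q(p)|^2\leq1. \]
Thus $|w_q(p)|\geq c_0$ for some $q$ with $1\leq|q|\leq q_0$. As $w$ is
real, we can take $q>0$.
\end{proof}

The second lemma finds a scale at which the heat kernel is almost
Gaussian.

\begin{lem}\label{lem:scale}
Let $x\in M$ and $\epsilon,\delta\in(0,1)$. There is a $\Lambda$ with
$2/\epsilon\leq\Lambda\leq(2/\epsilon)e^{C/\delta^2}$ such that the
following holds for the metric $\tilde g=\Lambda g$. If $e^{-f}$ is its
heat kernel based at $x$ at time $\frac12$, and
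$d\mu=e^{-f}dV_{\tilde g}$, then
\[ \int_M|\nabla^2f-\tilde g|_{\tilde g}^2\,d\mu\leq\delta^2. \]
\end{lem}
\begin{proof}
Write $H_\tau(x,\cdot)=(4\pi\tau)^{-n}e^{-f_\tau}$ for the heat kernel of
$g$, and let
\[ \mathcal{W}(\tau)=\int_M\big(\tau|\nabla f_\tau|^2+f_\tau-2n\big)
H_\tau\,dV. \]
Since $\Ric\geq0$, Ni~\cite[Theorems 0.1 and 0.2]{Ni} shows that
$\mathcal{W}\leq0$ and
\[ \mathcal{W}'(\tau)\leq-\frac1{2\tau}\int_M
|2\tau\nabla^2f_\tau-g|^2H_\tau\,dV. \]
By \eqref{eq:heat} we have $f_\tau\geq-C$, and so $\mathcal{W}\geq-C$, for
$\tau\leq1$. The integral on the right can therefore not exceed $\delta^2$
for all $\tau$ in $[\frac\epsilon4e^{-C'/\delta^2},\frac\epsilon4]$, if
$C'>2C$. Take a $\tau$ for which it does not, and set $\Lambda=1/(2\tau)$.
\end{proof}

The third lemma is an approximate form of the Lichnerowicz spectral gap.
It says that a section with moderately small derivative can be replaced by
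one with very small derivative.

\begin{lem}\label{lem:gap}
Let $d\mu=e^{-f}dV$ be a smooth probability measure on $M$, and write
$\|\cdot\|$ for the norm of $L^2(\mu)$. Let $D$ be a unitary connection on
a line bundle, with curvature $F$, and suppose that
$\|\nabla^2f-g\|+\|F\|\leq\delta$, where $0<\delta\leq1$. If $\sigma_0$ is
a Lipschitz section with $|\sigma_0|\leq1$ and $\|D\sigma_0\|\leq1$, then
there is a smooth section $\sigma$ with
\[ |\sigma|\leq1,\qquad\|D\sigma\|\leq C\delta,\qquad
\|\sigma\|^2\geq\|\sigma_0\|^2-2\|D\sigma_0\|^2-C\delta. \]
\end{lem}
\begin{proof}
Let $D^*$ be the adjoint of $D$ in $L^2(\mu)$, and $\Box=D^*D$. Let
$\sigma$ be any smooth section with $|\sigma|\leq1$. We apply the weighted
Weitzenb\"ock formula to the $1$-form $D\sigma$, whose exterior derivative
is $F\sigma$. This gives
\[ \|\Box\sigma\|^2+\|F\sigma\|^2\geq\|D^2\sigma\|^2
+\int_M\Big[(\Ric+\nabla^2f)(D\sigma,\overline{D\sigma})
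-C|F||D\sigma|^2\Big]d\mu, \]
where $D^2\sigma$ is the full second covariant derivative. By our
hypotheses and the Cauchy-Schwarz inequality,
\[ \|\Box\sigma\|^2\geq\|D^2\sigma\|^2+\|D\sigma\|^2-\delta^2
-C\delta\,\big\||D\sigma|^2\big\|. \]
To control the last term we integrate by parts and use $|\sigma|\leq1$:
\[ \int_M|D\sigma|^4d\mu=\int_M\big\langle\sigma,
D^*(|D\sigma|^2D\sigma)\big\rangle\,d\mu
\leq\int_M|D\sigma|^2\big(|\Box\sigma|+2|D^2\sigma|\big)\,d\mu. \]
Hence $\big\||D\sigma|^2\big\|\leq\|\Box\sigma\|+2\|D^2\sigma\|$, and
Young's inequality yields
\begin{equation}\label{eq:gap}
2\|\Box\sigma\|^2\geq\|D\sigma\|^2-C\delta^2.
\end{equation}

Now let $\sigma_r=e^{-r\Box}\sigma_0$. The maximum principle gives
$|\sigma_r|\leq1$, so \eqref{eq:gap} applies for all $r>0$. The energy
$E(r)=\|D\sigma_r\|^2$ satisfies
$E'=-2\|\Box\sigma_r\|^2\leq-E+C\delta^2$, and so
$E(r)\leq e^{-r}E(0)+C\delta^2$. Since $\frac{d}{dr}\|\sigma_r\|^2=-2E$,
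we also get
\[ \|\sigma_r\|^2\geq\|\sigma_0\|^2-2E(0)-2C\delta^2r. \]
We take $\sigma=\sigma_r$ with $r=1/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C0}]
We will fix a small $\epsilon$, and then a much smaller $\delta$, both
depending only on $n,\kappa$. Let $\Lambda,f,\mu$ be given by
Lemma~\ref{lem:scale}. From now on all norms and balls refer to the metric
$\tilde\omega=\Lambda\omega$. By \eqref{eq:heat},
\begin{equation}\label{eq:f}
f\geq-C\ \text{ on }M,\qquad f\leq C\ \text{ on }B=B(x,1).
\end{equation}
In particular $\mu(B)\geq c$. We also have
$\int|\nabla f|^2d\mu=\int\Delta f\,d\mu\leq C$.

Let $k=\lfloor\epsilon\Lambda\rfloor$, and apply Lemma~\ref{lem:circle} to
$(M,k\omega,L^k)$. We get $q\leq q_0$ and a section $\sigma_0$ of $L^{kq}$
with $|\sigma_0|\leq1$, $|\sigma_0(x)|\geq c_0$ and
$|\nabla\sigma_0|\leq\sqrt\epsilon$. The curvature of $L^{kq}$ is
$-\sqrt{-1}a\tilde\omega$, where
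$a=kq/\Lambda\in[\epsilon/2,q_0\epsilon]$. We almost cancel it by using the
unitary connection
\[ D=\nabla+\frac a2(\partial f-\dbar f),\qquad
F=-\sqrt{-1}a\,(\tilde\omega-\ddbar f). \]
If $\epsilon$ is small, then $a\leq1$ and $|\sigma_0|\geq c_0/2$ on $B$.
Thus
\[ \|F\|_{L^2(\mu)}\leq C\delta,\qquad
\|\sigma_0\|_{L^2(\mu)}\geq c_1,\qquad
\|D\sigma_0\|_{L^2(\mu)}\leq C\sqrt\epsilon, \]
with constants independent of $\epsilon$ and $\delta$. Fix $\epsilon$ so
that the last quantity is at most $c_1/2$. Constants may now depend on
$\epsilon$, but not on $\delta$. For small $\delta$, Lemma~\ref{lem:gap}
gives a smooth section $\sigma$ with $|\sigma|\leq1$,
$\|D\sigma\|_{L^2(\mu)}\leq C\delta$ and $\|\sigma\|_{L^2(\mu)}\geq c_1/2$.
The mean $\beta=\int|\sigma|\,d\mu$ is at least $c_1^2/4$. By the second
inequality in \eqref{eq:BL} and Kato's inequality,
\begin{equation}\label{eq:const}
\big\||\sigma|-\beta\big\|_{L^2(\mu)}\leq C\delta.
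\end{equation}

Let $p=\lceil1/a\rceil\leq C$, so that $b=pa\in[1,2]$. Our Gaussian
section is
\[ s_0=(e^{-af/2}\sigma)^p. \]
It is a section of $L^l$ for $l=pkq\leq2\Lambda$, and this bundle has
curvature $-\sqrt{-1}b\tilde\omega$. Since
$\dbar(e^{-af/2}\sigma)=e^{-af/2}D^{0,1}\sigma$, and $e^{-bf}\leq Ce^{-f}$
by \eqref{eq:f}, the unweighted norms satisfy $\|s_0\|_{L^2}\leq C$ and
$\|\dbar s_0\|_{L^2}\leq C\delta$. By \eqref{eq:Hor} and \eqref{eq:sup},
the holomorphic projection $s$ of $s_0$ satisfies
\[ \|s-s_0\|_{L^2}\leq C\delta,\qquad |s|+|\nabla s|\leq C. \]
Together with \eqref{eq:f} and \eqref{eq:const}, the first bound shows that
$|s|$ is within $C\delta$, in $L^2(B)$, of the function
$\beta^pe^{-bf/2}$. This function is at least some $c_2>0$ on $B$.
Averaging over $B(x,r)$ for $r\leq1$, and using the gradient bound, we get
\[ |s(x)|\geq c_2-C\delta r^{-n}-Cr. \]
Take $r=\delta^{1/(n+1)}$, and fix $\delta$ so small that
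$|s(x)|\geq c_2/2$. Since $\sup|s|\leq C$ and
$l\leq(4/\epsilon)e^{C/\delta^2}$, the proof is complete.
\end{proof}

\section{The limiting variety}\label{sec:limit}
Here we prove Proposition~\ref{prop:limit}. Constants are now independent
of $j$. The metrics $\omega_j$ have fixed volume and
$\Ric(\omega_j)\geq\frac T2\omega_j$. By the theorems of Myers and
Bishop-Gromov they satisfy the hypotheses of Theorem~\ref{thm:C0} with a
uniform $\kappa$. For each $j$ we give $L$ a $G$-invariant Hermitian metric
with curvature $-\sqrt{-1}\omega_j$.

Let $m_1=m_0\cdot l_0!$, with $l_0$ an integer, and $m=(n+2)m_1$. Write
$\rho_l$ for the sum of the squared norms of an $L^2(\omega_j)$-orthonormal
basis of $H^0(M,L^l)$. Taking powers of the sections in
Theorem~\ref{thm:C0}, and using \eqref{eq:sup}, we have
\begin{equation}\label{eq:rho}
C^{-1}\leq\rho_l\leq C,\qquad|\nabla\rho_l|\leq C
\qquad\text{for }l=m_1,m.
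\end{equation}
The next lemma is the effective finite generation of Li~\cite{Li12}.

\begin{lem}\label{lem:Skoda}
For $k\geq1$, every $s\in H^0(M,L^{km})$ is a homogeneous polynomial of
degree $k$ in an $L^2(\omega_j)$-orthonormal basis of $H^0(M,L^m)$, with
coefficients bounded by $C_k\|s\|_{L^2(\omega_j)}$.
\end{lem}
\begin{proof}
We use the global form of Skoda's division theorem~\cite{Sko, Siu}. Let
$e_i$ be holomorphic sections of a line bundle $E$ without common zeros,
let $|e|^2=\sum|e_i|^2$, and let $F$ be a Hermitian line bundle with
nonnegative curvature. Then every $s\in H^0(M,K_M\otimes F\otimes E^{n+2})$
can be written as $\sum e_is_i$ with $s_i$ holomorphic and
\[ \sum_i\int_M|s_i|^2|e|^{-2n-2}\leq(n+1)\int_M|s|^2|e|^{-2n-4}. \]
For $l\geq m$ we take $E=L^{m_1}$, with $e_i$ an orthonormal basis, and
$F=L^{l-m}\otimes K_M^{-1}$, where the last factor has the metric
$\omega_j^n$. By \eqref{eq:rho}, each $s\in H^0(M,L^l)$ is $\sum e_is_i$
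with $s_i\in H^0(M,L^{l-m_1})$ and $\|s_i\|_{L^2}\leq C\|s\|_{L^2}$.
Iterate this from $l=km$ until we reach sections of $L^m$, and then group
the factors $e_i$ into products of $n+2$. These products are bounded
sections of $L^m$.
\end{proof}

Consider the fixed embedding $M\subset\mathbf{P}^N$ given by $L^m$. Let
$Q_j$ be the Gram matrix of the coordinates $Z_0,\ldots,Z_N$ in
$L^2(\omega_j)$. It commutes with $G$, so $B_j=Q_j^{-1/2}\in\Gamma$. We
move $\omega_j$ to $M_j=B_jM$, where the coordinates are now an orthonormal
basis, and where $\alpha$ becomes $\frac1m\ddbar\log|A_jZ|^2$. On $M_j$ we
have $\omega_j=\omega_{FS}+\ddbar u_j$ for the $G$-invariant function
$u_j=-\frac1m\log\rho_m$. By \eqref{eq:rho} and \eqref{eq:sup},
\begin{equation}\label{eq:bounds}
|u_j|+|\nabla u_j|_{\omega_j}\leq C,\qquad\omega_{FS}\leq C\omega_j.
\end{equation}

We can assume that $A_j\to A$ and that $M_j\to W$ in the Hilbert scheme.
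The scheme $W$ is connected, has pure dimension $n$, and its support is the
Hausdorff limit of the $M_j$. For large $k$, the degree $k$ part of its
ideal is the limit of that of $M_j$.

Suppose that a homogeneous polynomial $P$ of degree $k$ vanishes on the
support of $W$. Then $\|P\|_{L^2(M_j,\omega_j)}\to0$. If $k=1$ this forces
$P=0$, so the support of $W$ lies in no hyperplane. If $k$ is large,
Lemma~\ref{lem:Skoda} gives polynomials $P_j\to0$ such that $P-P_j$
vanishes on $M_j$, so $P$ lies in the ideal of $W$. Hence $W$ is reduced.
By flatness, near each point of $W_\reg$ the $M_j$ are graphs over $W$ of
holomorphic maps tending to zero. Convergence of functions and tensors on
$M_j$ will always refer to these local parametrizations.

\begin{lem}\label{lem:cutoff}
Let $\Sigma\subset\mathbf{P}^N$ be an algebraic set not containing $W$.
There are smooth functions $\chi_R:\mathbf{P}^N\to[0,1]$, vanishing near
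$\Sigma$, and equal to $1$ on any given compact set disjoint from $\Sigma$
once $R$ is large, such that for all large $j$
\[ \int_{M_j}|\nabla\chi_R|^2_{\omega_j}\,\omega_j^n\leq CR^{-2}. \]
\end{lem}
\begin{proof}
Let $\Sigma$ be cut out by polynomials $P_i$ of degree $d$, scaled so that
the functions $w_\epsilon=\log\big(\epsilon+\sum|P_i|^2/|Z|^{2d}\big)$ are
at most $-1$ for small $\epsilon\geq0$. We have
$\ddbar w_\epsilon\geq-md\,\omega_{FS}$, so $\Delta w_\epsilon\geq-C$ on
$M_j$ by \eqref{eq:bounds}. For $\epsilon>0$ it follows that
\[ \int_{M_j}\frac{|\nabla w_\epsilon|^2}{w_\epsilon^2}\,\omega_j^n
=\int_{M_j}\frac{\Delta w_\epsilon}{w_\epsilon}\,\omega_j^n\leq C. \]
By Fatou's lemma $\nabla\log(-w_0)$ is bounded in $L^2(M_j,\omega_j)$. We
let $\chi_R=\zeta(R^{-1}\log(-w_0))$, where $\zeta$ is a fixed cutoff
function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\end{proof}

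Normality is proved by moving sections from $W$ back to $M_j$, as in
\cite{DS}.

\begin{lem}\label{lem:normal}
For $k\geq1$, every bounded holomorphic section of $\mathcal{O}(k)$ over
$W_\reg$ is the restriction of a polynomial. The variety $W$ is normal and
irreducible.
\end{lem}
\begin{proof}
Let $s$ be such a section, and let $\Sigma$ be the singular set of $W$.
Extend $s$ to a bounded smooth section $\tilde s$ over
$\mathbf{P}^N\setminus\Sigma$. For fixed $R$, the forms
$\dbar(\tilde s|_{M_j})$ tend to zero uniformly on the support of $\chi_R$,
when measured with $\omega_{FS}$ and hence also with $\omega_j$. So for
large $j$ we have $\|\dbar(\chi_R\tilde s)\|_{L^2(M_j,\omega_j)}\leq C/R$,
with $C$ independent of $R$. By \eqref{eq:Hor} and Lemma~\ref{lem:Skoda}
there are polynomials $P_j$ of degree $k$, with bounded coefficients, such
that $\|P_j-\chi_R\tilde s\|_{L^2(M_j,\omega_j)}\leq C/R$. By
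\eqref{eq:bounds}, a limit $P$ of these satisfies
\[ \int_W|P-\chi_Rs|^2\,\omega_{FS}^n\leq CR^{-2}. \]
Letting $R\to\infty$, we see that $s$ lies in the $L^2$-closure of a finite
dimensional space of polynomials, and so it is a polynomial.

In particular all sections of $\mathcal{O}(k)$ on the normalization of $W$
come from $W$. As $\mathcal{O}(1)$ is ample on the normalization, $W$ is
normal. Being connected, it is irreducible.
\end{proof}

It follows that $W_\reg$ is connected, and that $W^\circ$ is dense in $W$.
It remains to take the limit of the equations. Choose a nowhere vanishing
holomorphic section $\Omega_j$ of $K_{M_j}^m\otimes\mathcal{O}(1)$. After
scaling $\Omega_j$, equation \eqref{eq:path} becomes
\begin{equation}\label{eq:MAj}
\omega_j^n=e^{-t_ju_j}\left(\frac{|Z|}{|A_jZ|}\right)^{2(1-t_j)/m}d\nu_j,
\qquad d\nu_j=|\Omega_j(Z)|^{2/m}|Z|^{-2/m}.
\end{equation}
Since $|A_jZ|\leq|Z|$, we have $\int_{M_j}d\nu_j\leq C$. By the mean value
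inequality the $\Omega_j$ are locally bounded near $W_\reg$, so we can
assume that they converge to a holomorphic section $\Omega$ over $W_\reg$,
with $\int_W d\nu\leq C$. Near any point of $W^\circ$, \eqref{eq:MAj} and
\eqref{eq:bounds} give $d\nu_j\geq c\,\omega_{FS}^n$. So $\Omega$ is not
identically zero, and by Hurwitz's theorem it vanishes nowhere. This proves
(1).

Near any point of $W^\circ$ we now have $\omega_j^n\leq C\omega_{FS}^n$. As
$\omega_{FS}\leq C\omega_j$, the two metrics are uniformly equivalent
there. So $u_j$ has bounded Euclidean Laplacian, and is locally bounded in
$C^{1,\beta}$. We use the following regularity result: a plurisubharmonic
function with bounded Laplacian, whose complex Hessian has positive
H\"older continuous determinant, is in $C^{2,\beta}$ for some $\beta>0$,
with interior estimates. (By the construction of Y.~Wang~\cite{Wang} it
solves a concave, uniformly elliptic equation almost everywhere. It is then
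a viscosity solution~\cite{Lions}, and \cite[Theorems 6.6 and 8.1]{CaCa}
apply.) Together with the Schauder estimates, this lets us assume that
$u_j\to u$ smoothly on compact subsets of $W^\circ$. Then \eqref{eq:bounds}
and \eqref{eq:MAj} give (3), as well as (2) on $W^\circ$.

Finally let $T=1$, so that $\omega^n=e^{-u}d\nu$. Then $\omega$ is
uniformly equivalent to $\omega_{FS}$ on the part of $W^\circ$ near any
given point of $W_\reg$. Thus $u$ is bounded, and has bounded Euclidean
Laplacian outside a proper analytic subset. Such a subset is removable for
bounded harmonic functions, so $u$ extends across it with bounded
Laplacian. By the same regularity result $u$ is smooth on $W_\reg$. This
proves Proposition~\ref{prop:limit}. \qed

\section{Reductivity and the Futaki invariant}\label{sec:red}
We now work on $(W^\circ,\omega)$, which has volume at most that of $M$.
Let $\chi_R$ be given by Lemma~\ref{lem:cutoff} for
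$\Sigma=W\setminus W^\circ$. On $W^\circ$ these functions have compact
support, and $\|\nabla\chi_R\|_{L^2}\leq C/R$ by smooth convergence.
Consequently, for smooth $(2n-1)$-forms $\eta$,
\begin{equation}\label{eq:Stokes}
\int_{W^\circ}d\eta=0\qquad\text{if }\eta\in L^2\text{ and }d\eta\in L^1.
\end{equation}

Let $\mathcal{E}$ be the space of bounded, $G$-invariant, complex valued
solutions of $\Delta\theta=-2T\theta$ on $W^\circ$. It is closed under
conjugation. For $\theta\in\mathcal{E}$, integration by parts gives
\begin{equation}\label{eq:energy}
\|\nabla(\chi_R\theta)\|_{L^2}^2=2T\|\chi_R\theta\|_{L^2}^2
+\|\theta\nabla\chi_R\|_{L^2}^2.
\end{equation}
Hence $\nabla\theta\in L^2$, and then $\int\theta\,\omega^n=0$ by
\eqref{eq:Stokes}.

Let $\xi$ be a matrix whose flow preserves $W$. We view $\xi$ as a
holomorphic vector field on $\widehat W$, and define the Hamiltonian
\[ \theta_\xi=\xi(\phi)=h_\xi+\xi(u). \]
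This is a function on $W^\circ$, with
$\iota_\xi\omega=\sqrt{-1}\,\dbar\theta_\xi$. If $\theta_\xi=0$, then $\xi$
acts trivially on $W$, so it is a scalar, and $\theta_I=1/m$ shows that
$\xi=0$. Thus $\theta_\xi$ determines $\xi$. It follows that $\theta_\xi$
is $G$-invariant if and only if $\xi$ commutes with $G$. Pulling back
\eqref{eq:MA} by $e^{z\xi}$, and applying $\partial/\partial z$ at $z=0$,
we obtain
\begin{equation}\label{eq:lin}
\frac12\Delta\theta_\xi+T\theta_\xi
+\frac{1-T}{m}\frac{\langle A\xi Z,AZ\rangle}{|AZ|^2}
=\frac{\gamma(\xi)}{m}.
\end{equation}
The next two lemmas show that $\xi\mapsto\theta_\xi$ is an isomorphism from
$\mathfrak{s}$ to $\mathbf{C}\oplus\mathcal{E}$.

\begin{lem}\label{lem:bounded}
If $\xi\in\mathfrak{s}$, then $\theta_\xi\in\mathbf{C}\oplus\mathcal{E}$.
\end{lem}
\begin{proof}
The linear function $\gamma-(1-T)a$ takes the value $T\neq 0$ on $I$. So
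after adding a scalar to $\xi$ we can assume that
$\gamma(\xi)=(1-T)a(\xi)$. Then $\Delta\theta_\xi=-2T\theta_\xi$ by
\eqref{eq:lin}, and we only have to bound $\theta_\xi$.

For real $r$, the function $v_r=(e^{r\xi})^*\phi-\phi$ is smooth and
bounded on $U$. By \eqref{eq:MA} it satisfies
$(\omega+\ddbar v_r)^n=e^{-Tv_r}\omega^n$. The arithmetic-geometric mean
inequality gives
\[ n+\tfrac12\Delta v_r\geq ne^{-Tv_r/n}\geq n-Tv_r, \]
that is, $\Delta v_r\geq-2Tv_r$. The metrics $\omega_j$ satisfy a uniform
Sobolev inequality~\cite{Croke}, so the same inequality holds for compactly
supported functions on $W^\circ$. We can therefore apply Moser iteration to
the positive part $v_r^+$, with the test functions $\chi_R^2(v_r^+)^{p-1}$.
Since $v_r$ is bounded, the terms containing $\nabla\chi_R$ disappear as
$R\to\infty$. We get $\sup v_r^+\leq C\|v_r\|_{L^2}$, with $C$ independent
of $r$.

Since $-v_r=v_{-r}\circ e^{r\xi}$, the lower bound for $v_r$ is the upper
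bound for $v_{-r}$. For any compact $K\subset W^\circ$ it follows that
\[ \|v_r\|_{L^\infty}=\|v_{-r}\|_{L^\infty}
\leq C\sup_K\big(|v_r|+|v_{-r}|\big)
+C\,\Vol(W^\circ\setminus K)^{1/2}\|v_r\|_{L^\infty}. \]
Choose $K$ so large that the last term can be absorbed. As $\phi$ is
smooth, we obtain $\|v_r\|_{L^\infty}\leq C|r|$ for small $r$. Therefore
$2\,\mathrm{Re}\,\theta_\xi=\lim_{r\to0}v_r/r$ is bounded. The same
argument for $\sqrt{-1}\xi$ bounds the imaginary part.
\end{proof}

\begin{lem}\label{lem:holo}
Every $\theta\in\mathcal{E}$ is $\theta_\xi$ for some
$\xi\in\mathfrak{s}$.
\end{lem}
\begin{proof}
We can assume that $\theta$ is real. We first show that
$X=\nabla^{1,0}\theta$ is holomorphic and bounded, by working on the $M_j$.
There the Bochner-Kodaira formula and $\Ric(\omega_j)\geq t_j\omega_j$
give, for real functions $w$,
\begin{equation}\label{eq:BK}
4\|\dbar\nabla^{1,0}w\|_{L^2}^2\leq
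\|\Delta w\|_{L^2}^2-2t_j\|\nabla w\|_{L^2}^2.
\end{equation}
In particular the nonzero eigenvalues of $-\Delta$ are at least $2t_j$.

Extend $\theta$ smoothly to $\mathbf{P}^N\setminus\Sigma$. Let $w_j$ be the
restriction of $\chi_{R_j}\theta$ to $M_j$, minus its mean. Suppose that
$R_j\to\infty$ slowly enough. Then by \eqref{eq:energy} and
$\int\theta\,\omega^n=0$, the $w_j$ are bounded in $W^{1,2}$, they converge
to $\theta$ locally on $W^\circ$, and
\[ \epsilon_j=\|\nabla w_j\|_{L^2}^2-2t_j\|w_j\|_{L^2}^2\to0. \]
Expand $w_j$ in orthonormal eigenfunctions, with coefficients $c_i$ and
eigenvalues $2t_j+\nu_i$. Then $\nu_i\geq0$ and
$\epsilon_j=\sum\nu_ic_i^2$. The smoothing $w_j'=e^{2t_j}e^{\Delta}w_j$
therefore satisfies
\begin{gather*}
\|w_j'-w_j\|_{L^2}^2=\sum(1-e^{-\nu_i})^2c_i^2\leq\epsilon_j,\\
4\|\dbar\nabla^{1,0}w_j'\|_{L^2}^2\leq
\sum(2t_j+\nu_i)\nu_ie^{-2\nu_i}c_i^2\leq C\epsilon_j,
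\end{gather*}
where we used \eqref{eq:BK}. Also $|\nabla w_j'|\leq C$ by \eqref{eq:BL}
and \eqref{eq:heat}. Taking the limit on $W^\circ$ in the sense of
distributions, we find that $\dbar X=0$ and $|X|_\omega\leq C$.

Next we lift $X$ to the cone. Let $\zeta$ be a local holomorphic frame of
$\mathcal{O}(1)$, viewed as a fiber coordinate on $\widehat W$, and write
$\phi=\frac1m\log|\zeta|^2+\varphi$. There is a unique lift $\widehat X$ of
type $(1,0)$ with $\widehat X(\phi)=\theta$, namely
\[ \widehat X=X+m(\theta-X\varphi)\,\zeta\frac{\partial}{\partial\zeta}. \]
It is holomorphic, because $\dbar(X\varphi)=\dbar\theta$. For each
coordinate $Z_i$ we have $\widehat X(Z_i)=\nabla_XZ_i+m\theta Z_i$, where
$\nabla$ is the Chern connection of the metric $e^{-m\varphi}$. By
Proposition~\ref{prop:limit}(3) this is a bounded holomorphic section of
$\mathcal{O}(1)$ over $W^\circ$. It extends to $W_\reg$, and by
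Lemma~\ref{lem:normal} it is a linear form. So $\widehat X$ is given by a
matrix $\xi$. The flow of $\xi$ preserves $W$, and $\theta_\xi=\theta$, so
$\xi$ commutes with $G$. If $T=1$ we are done.

If $T<1$, then \eqref{eq:lin} and $\Delta\theta=-2T\theta$ show that
$\langle A(\xi-c)Z,AZ\rangle=0$ on $\widehat W$, for some constant $c$.
This expression is holomorphic in the first occurrence of $Z$ and
antiholomorphic in the second. Hence $\langle A(\xi-c)Z,AZ'\rangle=0$ for
all $Z,Z'$ in a small open subset of $\widehat W$, and such a subset spans
$\mathbf{C}^{N+1}$. The image of $A(\xi-c)$ is thus orthogonal to the image
of $A$, in which it is contained. So $A\xi=cA$, and $\xi\in\mathfrak{s}$.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:red}}
Let $K\subset S$ be the closed subgroup preserving the function $\phi$. It
is compact, because $u$ is bounded and $\widehat W$ spans
$\mathbf{C}^{N+1}$. Its Lie algebra is
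$\mathfrak{k}=\{\xi\in\mathfrak{s}:\mathrm{Re}\,\theta_\xi=0\}$. By
Lemmas~\ref{lem:bounded} and~\ref{lem:holo} the space
$\{\theta_\xi:\xi\in\mathfrak{s}\}$ is closed under conjugation, so
$\mathfrak{s}=\mathfrak{k}\oplus\sqrt{-1}\mathfrak{k}$. Thus the identity
component of the algebraic group $S$ has a Zariski dense compact subgroup,
and $S$ is reductive. \qed

\subsection*{Proof of Proposition~\ref{prop:Fut}}
Keep $\phi$ fixed, and define $\omega_{FS}$, $h_\xi$ and
$u=\phi-\frac1m\log|Z|^2$ using the given norm. The bounds
$\omega_{FS}\leq C\omega$ and $|\nabla u|\leq C$ still hold, since we have
changed $u$ by a smooth function on $\mathbf{P}^N$. For $r\in[0,1]$ put
\[ \omega_{(r)}=(1-r)\omega_{FS}+r\omega,\qquad
\theta_{(r)}=(1-r)h_\xi+r\theta_\xi. \]
Contracting $\partial u\wedge\omega_{(r)}^n=0$ with $\xi$ gives
$\xi(u)\,\omega_{(r)}^n=n\sqrt{-1}\partial u\wedge\dbar\theta_{(r)}
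\wedge\omega_{(r)}^{n-1}$. It follows that
\[ \frac{d}{dr}\big(\theta_{(r)}\omega_{(r)}^n\big)
=-d\big(n\theta_{(r)}\sqrt{-1}\partial u\wedge\omega_{(r)}^{n-1}\big). \]
By Lemma~\ref{lem:bounded}, the form in parentheses on the right is bounded
with respect to $\omega$. Integrating in $r$ and using \eqref{eq:Stokes},
we get
\[ \int_{W^\circ}\theta_\xi\,\omega^n=\int_Wh_\xi\,\omega_{FS}^n. \]
The case $\xi=I$ shows that $\int_{W^\circ}\omega^n=V$. We now average
\eqref{eq:lin} over $W^\circ$. The term $\Delta\theta_\xi$ lies in
$\mathcal{E}$, so it has mean zero, and we find that
\[ \frac TV\int_Wh_\xi\,\omega_{FS}^n+(1-T)\frac{a(\xi)}{m}
=\frac{\gamma(\xi)}{m}. \]
Substituting this into \eqref{eq:Fut} gives the result. \qed

\end{document}
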